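\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}{Problem}
\newcommand{\defin}[1]{\emph{#1}}
\newcommand{\En}{\mathcal E}
\newcommand{\Ot}{\tilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\avg}{avg}

\title{A cyclic Gray code for simple polytopes of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The flip graph of the arborescences of a directed graph is the graph of a simple polyhedron, and it may have no Hamiltonian cycle. Barnette conjectured that this cannot happen for a bounded simple polyhedron of dimension $d\ge4$. We prove the conjecture when $d$ is large and the Helly number of the facets is at most $d-d^{1-\alpha}$, for an absolute constant $\alpha>0$. Every simple $d$-polytope other than the simplex has Helly number at most $d$. The result covers all flag simple polytopes and all duals of neighbourly simplicial polytopes of large dimension, whatever their number of facets and the sizes of their $2$-faces.
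\end{abstract}

A \defin{Gray code} lists a family of objects so that each one arises from its predecessor by a single small change. It is thus a Hamiltonian path in the \defin{flip graph} that records these changes, or a Hamiltonian cycle if the list is cyclic (see the survey~\cite{Mut}). Knuth~\cite[Exercise 7.2.1.6--102]{Knu} asked whether the arborescences of a rooted directed graph have a Gray code that changes one arc at a time. Bonamy, Hoffmann, Legrand-Duchesne and Rote~\cite{BHLR} settled the case of tournaments, and Chen~\cite{Che} has since settled the general case. The code cannot always be made cyclic~\cite{RR,BHLR}.

Knuth's question is an instance of an older one. The arborescences are the vertices of the polyhedron of nonnegative flows that send one unit from the root to every other vertex, and the flips are its bounded edges. This polyhedron is \defin{simple}: the number of facets through each vertex equals the dimension. Bit strings, permutations and triangulations of a convex polygon also have the graph of a simple polyhedron as their flip graph. Those three polyhedra are bounded, and they do have Hamiltonian cycles. In dimension three, being simple and bounded is not enough~\cite{Tut}. Barnette conjectured that it is enough from dimension four on.

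\begin{problem}[Barnette, see~\cite{Gru,BP}]\label{prob:barnette}
Does the graph of every simple polytope of dimension at least four have a Hamiltonian cycle?
\end{problem}

Positive answers are known for structured families, among them the duals of cyclic polytopes~\cite{Kle}, prisms over simple $3$-polytopes~\cite{RB}, Coxeter permutahedra~\cite{CSW}, graph associahedra~\cite{MP}, and several families of simplicial hyperplane arrangements~\cite{KSSW}. Barnette's other conjecture, recently proved in~\cite{OAIb}, concerns bipartite graphs and dimension three.

We give a positive answer in high dimension under a single numerical condition. The \defin{Helly number} of a simple polytope is the largest size of an inclusion-minimal family of facets with empty intersection, that is, of a minimal non-face of the dual simplicial complex. For a simple $d$-polytope other than the simplex, it lies between $2$ and $d$.

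\begin{theorem}\label{thm:main}
There are constants $\alpha>0$ and $d_0$ such that every simple polytope of dimension $d\ge d_0$ and Helly number at most $d-d^{1-\alpha}$ has a Hamiltonian cycle.
\end{theorem}

The simple polytopes of Helly number $2$ are called \defin{flag}; they include the zonotopes of all simplicial arrangements. For the dual of a neighbourly simplicial polytope other than the simplex, Alexander duality bounds the Helly number by $\lceil d/2\rceil+1$.

\begin{corollary}
In all sufficiently large dimensions, flag simple polytopes and duals of neighbourly simplicial polytopes are Hamiltonian. In particular, the regions of every simplicial arrangement of large rank have a cyclic Gray code.
\end{corollary}

Theorem~\ref{thm:main} leaves Problem~\ref{prob:barnette} open in small dimensions and for the largest $d^{1-\alpha}$ values of the Helly number. Its proof relies on one recent preprint, the strong thin tree theorem~\cite{OAIa}.

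We construct a $2$-factor whose cycles can be merged along disjoint $4$-cycles, a standard operation for Gray codes. Its paths run through random layers, as in recent work on expanders~\cite{BJ,Muy}; see also~\cite{CHS} for random vertex sampling. The idea of fixing a thin tree and completing it by a flow comes from~\cite{AGMOS}. The main difficulty is that the number of vertices is not bounded in terms of $d$, and that large parts of the graph may contain no short cycle. In Section~\ref{sec:sampling} we use the planarity of the $3$-faces to show that random vertex sets nevertheless preserve all cuts. Section~\ref{sec:main} contains the construction.

\section{Preliminaries}

\subsection{Notations and glossary}

We fix a polytope as in Theorem~\ref{thm:main}, with graph $G=(V,E)$, and put
\[ K=\lceil d^{1/5}\rceil,\qquad \theta=d^{-2\alpha}. \]
Asymptotic notation refers to $d\to\infty$ and is uniform in the polytope. We write $\Ot(x)$ for a quantity of absolute value at most $d^{c\alpha}x$ when $d$ is large, where $c$ is an absolute constant. We take $\alpha<1/100$ so small that every $\Ot(d^{-1/100})$ below is $o(1)$.

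A \defin{polygon} is a $2$-face, seen as a cycle of $G$. The graph $G$ is $d$-regular, two edges with a common end lie on exactly one polygon, and two polygons share at most a vertex or an edge. In particular, the $d-1$ polygons through an edge are otherwise disjoint. Any two of them span a unique $3$-face.

When convenient, we identify a face with the set of facets containing it. Vertices, edges and polygons then have sizes $d$, $d-1$ and $d-2$. Two edges are \defin{cofacial} if they lie on a common polygon, that is, if they share $d-2$ elements. If two distinct edges are not cofacial, at most four edges are cofacial with both. The \defin{bundle} of a set $\sigma$ of $d$ facets consists of the edges of the form $\sigma-a$. We use the Helly number only through the following fact.

\begin{observation}\label{obs:bundle}
If $\sigma$ is not a vertex, its bundle has at most $d-d^{1-\alpha}$ edges.
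\end{observation}
\begin{proof}
A minimal subfamily of $\sigma$ with empty intersection contains every $a$ for which $\sigma-a$ is an edge.
\end{proof}

Let $\delta(S)$ be the set of edges leaving $S\subseteq V$. For edge weights $x$, let $\partial x(v)=\sum_{e\ni v}x_e$. For $\phi\colon V\to\mathbb R$ and $T\subseteq V$, put
\[ \nabla^\pm\phi(uv)=|\phi(u)\pm\phi(v)|,\qquad \En^\pm_T(\phi)=\frac1d\sum_{e\in E(G[T])}\nabla^\pm\phi(e),\qquad \En^\pm=\En^\pm_V, \]
and let $\avg\phi$ be the average of $\phi$ over $V$. The quantity $\En^-$ measures cuts: it is the integral of $|\delta(S)|/d$ over the level sets $S$ of $\phi$. The quantity $\En^+$ controls degrees, because
\begin{equation}\label{eq:dual}
|\ip{\partial x}{\phi}|\le d\,\|x\|_\infty\,\En^+(\phi).
\end{equation}

\subsection{Tools}

\begin{theorem}[\cite{OAIa}]\label{thm:thin}
There is a constant $C_0$ such that every $k$-edge-connected graph has a spanning tree containing at most a fraction $C_0/k$ of the edges of each cut.
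\end{theorem}

We also use the following classical results; see~\cite{Sch}.
\begin{enumerate}[label=(T\arabic*),nosep]
\item\label{t:split} In an Eulerian multigraph, suppose that any two of some terminals are joined by $k$ edge-disjoint paths. Then there is a $k$-edge-connected multigraph on the terminals whose edges represent edge-disjoint trails (Lov\'asz~\cite{Lov}). It contains $\lfloor k/2\rfloor$ edge-disjoint spanning trees (Nash-Williams, Tutte).
\item\label{t:lam} Integer lower and upper bounds on the sums over the members of two laminar families define an integral polyhedron in the nonnegative orthant.
\item\label{t:mat} The intersection of two matroid polytopes is integral.
\item\label{t:pm} A graph of even order has a perfect matching if it has edge weights $x\ge0$ with $\partial x=1$ that give every cut a weight of at least one.
\end{enumerate}

\medskip
Our random experiments consist of independent variables. An event holds \defin{overwhelmingly} if it fails with probability $O(d^{-c})$ for every constant $c$. We can \defin{ensure} a property if it follows from a family of such events in which each event depends on $d^{O(1)}$ variables and each variable occurs in $d^{O(1)}$ events. By the Lov\'asz local lemma, any bounded number of properties that we can ensure hold together with positive probability.

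\subsection{Polygons, cuts and squares}

Polygons can be arbitrarily long. The next lemma allows us to apply the local lemma all the same.

\begin{lemma}\label{lem:w}
There are integers $w(e,f)\ge0$, for each polygon $f$ and edge $e$ of $f$, such that $\sum_e w(e,f)\le3d$ for every $f$. Moreover, every edge $e$ has $w(e,f)<s$ for at most $2s+1$ polygons, and $w(e,f)=0$ for at most one.
\end{lemma}
\begin{proof}
The dual graph of a $3$-face is simple and planar, so it has an orientation with outdegrees at most three. Thus each $3$-face can assign each of its edges to one of its two polygons through that edge, with at most three edges per polygon. Let $w(e,f)$ count the $3$-faces that assign $e$ to $f$. A polygon lies in $d-2$ faces of dimension three, which gives the first claim. For fixed $e$, the numbers $w(e,f)$ are the scores of a tournament on the polygons through $e$. Any $k$ scores add up to at least $\binom k2$, which gives the other claims.
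\end{proof}

An event attached to an edge $e$ will only involve polygons with $w(e,f)>0$, and we bound the contribution of the remaining polygon deterministically. Each polygon then takes part in the events of at most $3d$ edges.

Fix a base vertex $z_f$ on each polygon $f$. The \defin{core} $C_\varepsilon(f)$ consists of $z_f$ and the vertices at distance at most two, along $f$, from an edge with $w(e,f)\ge\varepsilon d$. It has $O(1/\varepsilon)$ vertices. An edge $e$ \defin{owns} $f$ if $w(e,f)\ge d/8$. A polygon has at most $24$ owners, and an edge owns all but at most $d/4+1$ of its polygons.

We use two kinds of \defin{detours} $r$, each with a set $I(r)$ of avoided vertices.
\begin{itemize}[nosep]
\item If $a,u,b$ are consecutive on $f$ and $au$ owns $f$, the path $f-u$ from $a$ to $b$ is the detour $(a,u,b)$ around $u$. Put $I(r)=\{u\}$ and $\gap^\pm(r)=|\phi(a)-\phi(b)|$.
\item If $a,u,v,b$ are consecutive on $f$ and $uv$ owns $f$, the path $f-u-v$ is a detour around $uv$. Put $I(r)=\{u,v\}$ and $\gap^\pm(r)=|\phi(a)\pm\phi(b)|$. We allow $a=b$.
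\end{itemize}
A polygon carries at most $72$ detours. Summing along $r$, with alternating signs in the case $+$, gives
\begin{equation}\label{eq:gap}
\gap^\pm(r)\le\sum_{g\in r}\nabla^\pm\phi(g)+\begin{cases}2|\phi(a)|&\text{if the sign is $+$ and $f$ is odd,}\\0&\text{otherwise.}\end{cases}
\end{equation}
For $a,b\in N(u)$, there are at least $d/3$ vertices $c$ such that $(a,u,c)$ and $(b,u,c)$ are both detours. Hence
\begin{equation}\label{eq:var}
\var_\phi(u):=\frac1{d^2}\sum_{a,b\in N(u)}|\phi(a)-\phi(b)|\le\frac6{d^2}\sum_{r\text{ around }u}\gap^\pm(r).
\end{equation}

\begin{lemma}\label{lem:cuts}
Every $S\subseteq V$ satisfies $|\delta(S)|\ge\frac d2\min(|S|,|V\setminus S|,2K)$. If $G$ is not bipartite, then $K\avg|\phi|\le4\En^+(\phi)$ for every $\phi$.
\end{lemma}
\begin{proof}
Let $Z$ be $\delta(S)$ or $E\setminus\delta(S)$, and suppose that $0<|Z|\le Kd$. We show that moving some vertex into or out of $S$ decreases $|Z|$ by at least $d/2$.

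No $3$-face contains exactly one edge of $Z$. This is clear for a cut. In the other case, that $3$-face would have exactly two odd polygons, and they would be adjacent, which is impossible by a theorem of Fisk~\cite{Fis,Izm}. Call a polygon through $e\in Z$ \defin{lonely} if it has no other edge in $Z$. Two lonely polygons through $e$ span a $3$-face with another edge of $Z$. That edge is not cofacial with $e$, so it determines the $3$-face. Thus $e$ lies on at most $k=2\sqrt{Kd}$ lonely polygons.

Fix $e\in Z$, and choose a second edge $e'\in Z$ on each of its other polygons. Chosen edges with different sets $e\cup e'$ are not cofacial. If there were $2K$ such sets, counting the edges of $Z$ cofacial with their representatives would give $|Z|\ge2K(d-1-k)-8K^2>Kd$. So the bundle of some $\sigma$ has $t\ge d/(3K)$ edges in $Z$.

Consider the $t(d-t)$ polygons $\sigma-a-b$ with $\sigma-a\in Z$ and $\sigma-b\notin Z$. All but $tk$ of them contain an edge of $Z$ outside the bundle, and these edges are distinct. Hence $t(d-t-k)\le Kd$, and $t\ge d-k-3K^2=d-O(d^{3/5})$. By Observation~\ref{obs:bundle}, $\sigma$ is a vertex, and we move it.

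Repeating this empties $Z$ within $2|Z|/d$ moves, which proves the first claim. It also shows that if $G$ is not bipartite, every bipartition leaves more than $Kd$ edges inside its parts.

For the second claim, write $\phi=\int_0^\infty\operatorname{sign}(\phi)1_{|\phi|>s}\,ds$. This reduces it to $\phi$ with values in $\{0,\pm1\}$, say with support $S$. If $|V\setminus S|\le K/2$, at least $Kd/2$ edges inside $S$ join equal signs, so $\En^+(\phi)\ge K$. Otherwise $\En^+(\phi)\ge|\delta(S)|/d\ge K|S|/(4|V|)$.
\end{proof}

Next we locate the $4$-cycles. The proof localises the usual count of short faces by a linear function~\cite{Kho}.

\begin{lemma}\label{lem:squares}
There is a family of $4$-cycles, called \defin{squares}, covering a set $W\subseteq V$, with the following properties. Each square $Q$ is a polygon, and has weight $m_Q=d^{-2}$, or spans a clique, and has weight $m_Q=d^{-3}$.
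\begin{enumerate}[label=(\arabic*),nosep]
\item The squares through one given vertex weigh at most $1$ in total, and those through two given vertices weigh at most $3/d$.
\item Each side of a square is a side of squares of total weight $\Omega(1/d)$. Each vertex of $W$ is incident with at least $d/20$ sides.
\item Some acyclic flow, with no arc entering $W$ and at most $50/d$ on each edge, sends one unit from $W$ to every vertex outside $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with all quadrilateral polygons. As long as an edge lies on some but fewer than $d/20$ of them, discard those. Then add all $4$-cycles of all cliques of size at least $d/20+2$. Properties (1) and (2) follow.

Let $U\subseteq V\setminus W$. The triangles through an edge span a clique, because their vertices are $d$-subsets of one $(d+1)$-set. So an edge inside $U$ lies on fewer than $d/20$ triangles. Every quadrilateral inside $U$ was discarded at an edge inside $U$. Thus $U$ contains at most $d^2|U|/30$ polygons of length at most four.

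Take a generic linear function, and count the pairs $(u,f)$ in which $u\in U$ is the top or the bottom of the polygon $f$. Each $u$ is in at least $d(d-2)/4$ pairs. The polygons that leave $U$ give at most $d|\delta(U)|$ pairs. A polygon inside $U$ gives two pairs, and $2\le\frac25|f|+\frac45\cdot1_{|f|\le4}$. Therefore
\[ \tfrac14d(d-2)|U|\le d|\delta(U)|+\tfrac15d^2|U|+\tfrac2{75}d^2|U|. \]
So $|\delta(U)|\ge d|U|/50$, and (3) follows from the max-flow min-cut theorem.
\end{proof}

\section{Random sets preserve the cuts}\label{sec:sampling}

\subsection{Odd polygons}

The last term of \eqref{eq:gap} needs separate treatment: odd polygons may be so sparse that random errors do not cancel near any one of them. We gather them into blocks along spanning trees. Put
\[ \omega(z)=d^{-2}\,|\{f\text{ odd}:z\in C_\theta(f)\}|,\qquad \odd(\sigma)=d^{-2}\sum_{f\text{ odd}}\sigma(z_f). \]
Summing around each odd polygon gives, for all $\sigma\ge0$ and all $\phi$,
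\begin{equation}\label{eq:odd}
d^{-2}\sum_{f\text{ odd}}\max_f\sigma\le\odd(\sigma)+\En^-(\sigma),\qquad d^{-2}\sum_{f\text{ odd}}\max_f|\phi|\le\En^+(\phi).
\end{equation}

A random vector $t\in\mathbb R^V$ is an \defin{error vector} if it satisfies three conditions.
\begin{itemize}[nosep]
\item The entry $t(z)$ depends only on variables at bounded distance from the cores $C_\theta(f)\ni z$ of odd polygons.
\item We can ensure that $t(z)=\Ot(\omega(z))$ for all $z$.
\item For each fixed $a\in[-1,1]^V$ with $\ip{|a|}{\omega}\le2\sqrt K$, overwhelmingly $\ip at=\Ot(K^{1/4})$.
\end{itemize}

\begin{lemma}\label{lem:error}
For an error vector $t$, we can ensure that for all $\psi\colon V\to\mathbb R$,
\begin{equation}\label{eq:error}
|\ip t\psi|\le o(1)\bigl(\odd(|\psi|)+K\avg|\psi|\bigr)+\bigl(O(\|t\|_\infty)+o(1)\bigr)\En^-(\psi).
\end{equation}
We can also ensure that if $\|t\|_\infty=o(1)$, then $|\ip t\phi|+|\ip t{|\phi|}|\le o(1)\En^+(\phi)$ for all $\phi$.
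\end{lemma}
\begin{proof}
If $G$ is bipartite then $t=0$, so assume that it is not. We first fix a set of \defin{anchors} such that each vertex $z$ has $n(z)\ge d/(2K)$ anchors among its neighbours, and each edge lies on $O(d/K)$ detours around anchors. Chernoff's bound ensures this for a random set of density $1/K$.

For $S\subseteq V$, let $S^\circ$ be the set of anchors with more than $d/2$ neighbours in $S$, and let $m(u)=\min(|N(u)\cap S|,|N(u)\setminus S|)$. Since $m(u)\le d\var_{1_S}(u)$, inequalities \eqref{eq:gap} and \eqref{eq:var} give
\begin{equation}\label{eq:minor}
\sum_{u\text{ anchor}}m(u)=O(|\delta(S)|/K).
\end{equation}
Move any $s\in\mathbb R^V$ to the anchors by setting $s^\circ(u)=\sum_{z\in N(u)}s(z)/n(z)$. By \eqref{eq:minor},
\begin{equation}\label{eq:move}
|s(S)-s^\circ(S^\circ)|=O(\|s\|_\infty|\delta(S)|/d).
\end{equation}

Double the edges of $G$. For each anchor $u$, add a terminal joined by $2K$ parallel edges to each neighbour of $u$. A cut separating two terminals either separates one of them from half of its neighbours, or has at least $d/2$ vertices of $G$ on each side. In both cases it has at least $Kd$ edges, by Lemma~\ref{lem:cuts}. So \ref{t:split} gives $\lfloor Kd/2\rfloor$ spanning trees on the anchors. By \eqref{eq:minor}, the set $S$ together with the terminals of $S^\circ$ defines a cut of size $O(|\delta(S)|)$. Hence for every $S$, one of the trees has $O(|\delta(S)|/(Kd))$ edges leaving $S^\circ$.

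Let $\nu=\omega+\sqrt K/|V|\le2$. For each tree, represent the anchors $u$, in depth-first order, by consecutive intervals of lengths $\nu^\circ(u)$. Divide their union into \defin{blocks} of lengths between $\sqrt K$ and $2\sqrt K$, and spread $t^\circ(u)$ evenly over the interval of $u$. A block then receives $\ip at$ for a fixed $a\in[0,1]^V$, and its length is $\ip a\nu$. So overwhelmingly it receives at most $K^{1/3}$ in absolute value. We can ensure this for all blocks of all trees, since a nonzero value of $\omega^\circ$ lies between $d^{-3}$ and $2K$.

Given $S$, use the tree found above. The blocks that lie within $S^\circ$ contribute at most $K^{-1/6}\nu^\circ(S^\circ)$ to $|t^\circ(S^\circ)|$. Only $O(|\delta(S)|/(Kd))$ blocks are split by $S^\circ$, and each contributes $\Ot(\sqrt K)$. With \eqref{eq:move} for $t$ and $\nu$, we obtain
\[ |t(S)|\le K^{-1/6}\nu(S)+\bigl(O(\|t\|_\infty)+o(1)\bigr)|\delta(S)|/d. \]
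Integrate over the sets $\{\psi>s\}$ and $\{\psi<-s\}$ for $s>0$. This gives \eqref{eq:error}, because $\ip\omega{|\psi|}=\Ot(\odd(|\psi|)+\En^-(\psi))$ by \eqref{eq:odd}.

The bound on $\ip t{|\phi|}$ follows from \eqref{eq:odd}, Lemma~\ref{lem:cuts} and $\En^-(|\phi|)\le\En^+(\phi)$. For $\ip t\phi$, let $\chi\colon V\to\{\pm1\}$ define a maximum cut. This cut contains at least half of every cut, so $\En^-(\chi\phi)\le2\En^+(\phi)$. Now apply \eqref{eq:error} to the error vector $\chi t$ and to $\psi=\chi\phi$.
\end{proof}

In the rest of this section, $T$ contains each vertex independently with a constant probability $p$. We ensure that every vertex has between $pd/2$ and $2pd$ neighbours in $T$.

\begin{observation}\label{obs:error}
Suppose that each odd polygon $f$ adds $O(1)$ terms to entries $t(z)$ with $z\in C_\theta(f)$. Suppose that each term is $O(d^{-2})$, has mean zero, and depends on the membership in $T$ of $O(1)$ vertices of $C_\theta(f)$. Then $t$ is an error vector. If no term of $t(z)$ depends on $z$ itself, we can ensure that $\|t\|_\infty=o(1)$.
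\end{observation}
\begin{proof}
Use the bounded differences inequality. A vertex changes $\ip at$ by $O(1)$, and these changes add up to $O(\ip{|a|}\omega)$. A vertex other than $z$ shares fewer than $d$ polygons with $z$, so it changes $t(z)$ by $O(1/d)$, and these changes add up to $O(1)$.
\end{proof}

\subsection{Lower and upper bounds}

The \defin{$\pm$-extension} of $\phi\colon T\to\mathbb R$ gives each $u\notin T$ the value $\mp$ the average of $\phi$ over $N(u)\cap T$.

\begin{lemma}\label{lem:lower}
We can ensure that for both signs, every $\pm$-extension satisfies $\En^\pm(\phi)\le C(p)\,\En_T^\pm(\phi)$, where $C(p)$ depends only on $p$.
\end{lemma}
\begin{proof}
Fix a constant $\varepsilon<1/8$. Give a detour $r$ on a polygon $f$ the weight
\[ \lambda_r=p^{-|D|}\,1_{D\subseteq T},\qquad\text{where }D=C_\varepsilon(f)\setminus I(r). \]
This weight is bounded, has mean one, and vanishes unless both ends of $r$ are in $T$. We ensure four estimates.
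\begin{enumerate}[label=(\alph*),nosep]
\item The detours around each edge weigh at least $d/2$ in total.
\item For distinct $a,b\in N(u)\cap T$, we have $\sum_c\lambda_{(a,u,c)}\lambda_{(b,u,c)}\ge d/4$.
\item For each edge $au$, the detours that end at $a$ and avoid $u$, on polygons through $au$, weigh $O(d/p)$ in total.
\item For each edge $g$, the detours through $g$ on polygons with $w(g,f)<\varepsilon d$ weigh $O(\varepsilon d/p^2)$ in total.
\end{enumerate}
Indeed, condition on the vertices named in the estimate. The contributions of the different polygons, or of the different $c$ in (b), are then independent and bounded, and Hoeffding's inequality applies. In (d) there are at most $2\varepsilon d+1$ polygons, and each conditional mean $\mathbb E\lambda_r$ is at most $p^{-2}$.

We drop the sign from the notation. For $u\notin T$, estimates (b) and (c) give
\[ \sum_{a\in N(u)\cap T}\nabla\phi(ua)\le\frac2{pd}\sum_{a,b\in N(u)\cap T}|\phi(a)-\phi(b)|\le\frac{O_p(1)}d\sum_{r\text{ around }u}\lambda_r\gap(r). \]
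A detour $r$ from $a$ to $b$ around $uv$ gives $\nabla\phi(uv)\le\nabla\phi(au)+\nabla\phi(vb)+\gap(r)$. Average this with the weights $\lambda_r$ and sum over all edges. By (a), (c) and the last display,
\[ \En(\phi)\le O_p(1)\Bigl(\En_T(\phi)+d^{-2}\sum_r\lambda_r\gap(r)\Bigr), \]
with a constant independent of $\varepsilon$. If $\lambda_r>0$, every edge $g$ of $r$ with $w(g,f)\ge\varepsilon d$ lies in $G[T]$. Using (d) for the other edges, we get
\begin{equation}\label{eq:load}
d^{-2}\sum_r\lambda_r\sum_{g\in r}\nabla\phi(g)\le O_{p,\varepsilon}(1)\En_T(\phi)+O_p(\varepsilon)\En(\phi).
\end{equation}
Take $\varepsilon$ small in terms of $p$. By \eqref{eq:gap}, this proves the lemma for the sign $-$.

For the sign $+$, let $\sigma$ be the $-$-extension of the restriction of $|\phi|$ to $T$. The case just proved gives $\En^-(\sigma)=O_p(\En_T^+(\phi))$. The extra terms of \eqref{eq:gap} are values of $2\sigma$, so \eqref{eq:odd} yields
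\begin{equation}\label{eq:almost}
\En^+(\phi)\le O_p(1)\bigl(\En^+_T(\phi)+\odd(\sigma)\bigr).
\end{equation}
We may assume that $G$ is not bipartite. Take a second constant $\varepsilon'$, and define $\lambda'_f$ like $\lambda_r$, with $D=C_{\varepsilon'}(f)$. We ensure (d) for these weights too. If $f$ is odd and $\lambda'_f>0$, then $2\sigma(z_f)\le\sum_{g\in f}\nabla^+\phi(g)$. As in \eqref{eq:load},
\[ d^{-2}\sum_{f\text{ odd}}\lambda'_f\,\sigma(z_f)\le O_{p,\varepsilon'}(1)\En^+_T(\phi)+O_p(\varepsilon')\En^+(\phi). \]
The left side is $\odd(\sigma)+\ip t\sigma$, where $t$ is a bounded error vector by Observation~\ref{obs:error}. Also $K\avg\sigma=O_p(K\avg|\phi|)=O_p(\En^+(\phi))$ by Lemma~\ref{lem:cuts}. So \eqref{eq:error} gives
\[ \odd(\sigma)\le O_{p,\varepsilon'}(1)\En_T^+(\phi)+O_p(\varepsilon')\En^+(\phi). \]
Substitute this in \eqref{eq:almost} and take $\varepsilon'$ small.
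\end{proof}

The \defin{double cover} of a graph has two vertices $u^+,u^-$ for each vertex $u$, and two edges $u^+v^-,u^-v^+$ for each edge $uv$.

\begin{lemma}\label{lem:conn}
Let $T$ be as in Lemma~\ref{lem:lower}. Every cut of $G[T]$ with more than $2K$ vertices on each side has $\Omega_p(Kd)$ edges. The double cover of $G[T]$ is $\lfloor pd/4\rfloor$-edge-connected if $G$ is not bipartite, and consists of two such graphs otherwise.
\end{lemma}
\begin{proof}
The $-$-extension of the indicator of one side has $\En^-\ge K$, by Lemma~\ref{lem:cuts} applied to its level sets. This gives the first claim. With the minimum degree, it shows that $G[T]$ is $\lfloor pd/4\rfloor$-edge-connected, which settles the bipartite case.

Otherwise, let $X$ be a nonempty proper set of vertices of the cover. If $|X\cap\{u^+,u^-\}|$ is not constant, then every edge along which it changes has a copy leaving $X$, and these edges include a cut of $G[T]$. If it is constant, it equals one, and $X$ defines $\phi\colon T\to\{\pm1\}$. The cut then has size $d\En^+_T(\phi)=\Omega_p(Kd)$ by Lemmas~\ref{lem:lower} and~\ref{lem:cuts}, as $|T|\ge p|V|/2$.
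\end{proof}

\begin{lemma}\label{lem:upper}
We can ensure the following, with an absolute implied constant. If $B\ge1$ and $\frac1d\sum_{a\in N(u)}\nabla^+\phi(ua)\le B\var_\phi(u)$ for all $u\in T$, then $\En^+_T(\phi)=O(Bp^2)\En^+(\phi)$.
\end{lemma}
\begin{proof}
For $i=1,2$, let $\Gamma_i=d^{-2}\sum\gap^+(r)$, over the detours with $|I(r)|=i$ and $I(r)\subseteq T$. We ensure that every edge lies on $O(p^id)$ of these detours. The sums in \eqref{eq:gap} then contribute $O(p^i)\En^+(\phi)$ to $\Gamma_i$.

In the extra terms of \eqref{eq:gap}, replace $1_{I(r)\subseteq T}$ by its mean $p^i$. They then contribute $O(p^i)\En^+(\phi)$ by \eqref{eq:odd}. The ends of $r$ are not in $I(r)$, so by Observation~\ref{obs:error} and Lemma~\ref{lem:error} the replacement costs $o(1)\En^+(\phi)$. Thus $\Gamma_i=O(p^i)\En^+(\phi)$.

For an edge $uv$ of $G[T]$, averaging over the detours around it gives
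\[ \nabla^+\phi(uv)\le2B\var_\phi(u)+2B\var_\phi(v)+\frac2d\sum_{r\text{ around }uv}\gap^+(r). \]
By \eqref{eq:var}, we conclude that $\En_T^+(\phi)\le24Bp\,\Gamma_1+2\Gamma_2$.
\end{proof}

\section{A Gray code for simple polytopes}\label{sec:main}

We choose disjoint squares and cover $G$ by paths that start at their vertices. The free ends of the paths include independent samples $R,T_1,\dots,T_N$ of the vertices, in the sense of Section~\ref{sec:sampling}. A matching inside the sets $T_j$ makes the whole structure connected. A perfect matching on the remaining ends, found with the help of $R$, then completes a $2$-factor.

We choose constants in the following order. Let $\Delta=\lceil18C_0\rceil$ and $N=\Delta^2$. Take $\beta>0$ small, an integer $L$ large, and $\eta=1/(2L)$. Then take $\gamma>0$ small, with $(N+1)\gamma\le1/L$. Finally take $\ell>N$ so large that the probability distribution $\pi_1,\dots,\pi_\ell$ with $\pi_{j+1}=\frac32\pi_j$ has $\pi_N\le\gamma/2$.

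\subsection{Structure of each type}

Independently, each vertex joins at most one of the sets $R,T_0,\dots,T_N$: it joins $R$ with probability $\eta$, and each $T_j$ with probability $\gamma$. Independently, each square $Q$ is \defin{proposed} with probability $\beta m_Q$. It also receives a \defin{level} $j$ with probability $\pi_j$, and a uniformly random numbering $1,2,3,4$ of its vertices in cyclic order.

A proposed square is a \defin{switch} if it avoids $R,T_0,\dots,T_N$ and all other proposed squares. This has probability $p_Q\in[\beta m_Q/2,\beta m_Q]$. The sides $12$ and $34$ of a switch are \defin{switch edges}. Put
\[ y_e=\frac18\sum_{Q\text{ with side }e}p_Q,\qquad q=\partial y. \]
Then $e$ is a switch edge with probability $4y_e$. By Lemma~\ref{lem:squares}, $y_e\le\beta/d$, and $q=\Theta(\beta)$ on $W$.

Every vertex will get a \defin{type}. The vertex numbered $i$ in a switch of level $j$ has type $(j,i)$; the probability of this type is $\pi_jq$. The other types are $A$, $B_0,\dots,B_L$, $T_0,\dots,T_N$ and $Y$, and the vertices of $R$ have type $Y$. We use the name of a type also for its set of vertices.

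Paths will go from an \defin{exit} of one vertex to an \defin{entry} of a neighbour. The types $A$, $B_i$ and $T_0$ have both. The types $Y$, $T_1,\dots,T_N$ and $(j,1)$ with $j\ge2$ have only an entry. The remaining types have only an exit.

We first describe the expected numbers of such steps. They depend on edge weights $x\in[1/(\Lambda d),2/(\Lambda d)]^E$, where $\Lambda=(L+1)(L+3)$. Put
\[ \rho=(L+1)\partial x+(N+1)\gamma-(\pi_1+\dots+\pi_N)q=\Theta(1/L). \]
Fix a path decomposition of the flow of Lemma~\ref{lem:squares}, and multiply the paths ending at $v$ by $\rho(v)$. This gives an acyclic flow $F$ with values $O(1/(Ld))$. For $v\in W$, let $b(v)=\rho(v)+\sum_uF(v,u)=\Theta(1/L)$. On the sides of squares, put
\[ k(u,v)=\frac{y_{uv}\,b(v)}{2q(v)}, \]
and put $k=0$ elsewhere. Each row of the table defines a \defin{stream} from one type to another, by its mass on each ordered pair $(u,v)$ of adjacent vertices. We set $\pi_0=0$.

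\begin{center}
\begin{tabular}{llll}
exit at $u$&entry at $v$&mass&range\\\hline
$(j,2)$&$(j+1,1)$&$\pi_jy_{uv}$&$j<\ell$\\
$(j,3)$&$(j+1,1)$&$\pi_jy_{uv}/2$&$j<\ell$\\
$(j,4)$&$T_j$&$\pi_jy_{uv}$&$1\le j\le N$\\
spare&$B_0$&$k(u,v)$\\
spare&$A$&$k(v,u)$\\
spare&$Y$&$y'_{uv}:=\kappa y_{uv}-k(u,v)-k(v,u)$\\
$A$&$B_0$&$k(u,v)$\\
$B_0$&$B_0$&$F(u,v)$\\
$B_0$&$T_j$&$\gamma/d-\pi_jy_{uv}$&$0\le j\le N$\\
$B_i$&$B_{i+1}$&$(L-i)x_{uv}$&$0\le i<L$\\
$B_i$&$Y$&$x_{uv}$&$0\le i\le L$\\
$T_0$&$Y$&$\gamma/(2d)$
\end{tabular}
\end{center}

Here the exit of a type $(j,i)$ has total mass $\pi_jq$, and the part left by the first three rows is \defin{spare}. The spare masses are constant multiples of $q$ and add up to $\kappa q$, where $1/2\le\kappa\le4$. The three spare streams are divided among these types in proportion. As $L$ is large, $y'\ge y/4$.

We also reserve \defin{final masses} for the edges that will join two free ends. On an edge $e$, they are $\gamma/(2d)$ for the type $T_0$, $\gamma/d$ for each other type $T_j$, and $(L+1)x_e+y'_e+\gamma/(2d)$ for the type $Y$.

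For a type $\tau=(j,i)$, let $p_\tau=\pi_jq$. For any other type, let $p_\tau(v)$ be the total mass arriving at its entry at $v$. In particular $p_{T_j}=\gamma$, $p_Y\ge\eta$, and $p_{B_0}=b$ on $W$. The following facts can be read from the table. Call the exits of the types $A$, $(j,2)$ with $j<\ell$, and $(j,4)$ with $j\le N$ \defin{rigid}.

\begin{enumerate}[label=(S\arabic*),nosep]
\item\label{s:deg} Each entry and each exit of type $\tau$ carries mass $p_\tau$, except that the exit of $T_0$ carries $p_{T_0}/2$. The final mass at a vertex is $p_\tau$ for $Y,T_1,\dots,T_N$, and $p_{T_0}/2$ for $T_0$.
\item\label{s:small} All masses are $O(1/d)$, and all nonzero values $p_\tau(v)$ are $\Omega(1)$.
\item\label{s:acyclic} The streams form an acyclic directed graph on the pairs (vertex, type).
\item\label{s:share} Every entry gets at least a third of its mass from exits that are not rigid. Every exit that is not rigid sends a fraction $\Omega(1)$ of its mass to $Y$. Every entry of $Y$ gets a fraction $\Omega(1)$ of its mass from $T_0$.
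\end{enumerate}

\begin{lemma}\label{lem:fix}
We can choose $x$ so that on every edge $e$, the streams in both directions, the final masses and $4y_e$ add up to $2/d$. Then $\sum_\tau p_\tau=1$.
\end{lemma}
\begin{proof}
The sum is $\Lambda x_e+r_e(x)$, where $r$ is affine and $0\le r_e(x)=O(\beta+1/L)/d$ with an absolute constant. Thus $r_e(x)\le1/d$. The map $x\mapsto(2/d-r(x))/\Lambda$ sends the box of allowed weights to itself, and has a fixed point by Brouwer's theorem. By \ref{s:deg}, summing over the edges at $v$ gives $2\sum_\tau p_\tau(v)=2$.
\end{proof}

\subsection{Choosing the types at random}

Each vertex that has no type yet picks one of $A,B_0,\dots,B_L,Y$ with an independent random choice. By Lemma~\ref{lem:fix}, the probabilities can be chosen so that $v$ ends up with type $\tau$ with probability exactly $p_\tau(v)$. The \defin{status} of a vertex is its type, together with its switch edge if it has one. Statuses are nearly independent.

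\begin{lemma}\label{lem:weak}
\begin{enumerate}[label=(\arabic*),nosep]
\item The joint law of the types of two distinct vertices is within $O(1/d)$ of the product law.
\item Let $X$ be a function of the statuses that changes by at most $c_v$ with the status of $v$, plus the sum of constants $a_e$ over the switch edges $e$. Then overwhelmingly $X-\mathbb EX=\Ot(s)$, where
\[ s^2=\sum_vc_v^2+\frac1d\sum_ea_e^2+\max_ea_e^2. \]
\end{enumerate}
\end{lemma}
\begin{proof}
To \defin{read} a vertex is to reveal its own variable and those of the squares through it. The type of $u$ is found by reading $u$ and, if exactly one square through $u$ is proposed, the other three vertices of that square. By Lemma~\ref{lem:squares}(1), a fixed vertex other than $u$ lies on a proposed square revealed in this process with probability $O(1/d)$. Run the process for two vertices on independent copies of the variables. With probability $1-O(1/d)$, no vertex read in one run is the start of the other run or lies on a proposed square revealed by it. The two runs are then consistent with a single experiment, which proves (1).

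For (2), let $X^{(i)}$ be the value after resampling the $i$-th variable, and let $\mathcal V=\sum_i\mathbb E'(X-X^{(i)})^2$, the expectation being over the resampling. For each fixed $n\ge2$, we have $\|X-\mathbb EX\|_n=O(\|\mathcal V\|_{n/2}^{1/2})$ by~\cite[Theorem 2]{BBLM}. Put $b_Q=\sum_{v\in Q}c_v+\sum_{e\in Q}|a_e|$.

Resampling a vertex affects that vertex and at most one proposed square through it. Resampling a square $Q$ matters only if $Q$ is proposed before or after. It then affects $Q$ and at most four proposed squares $Q'$ that meet $Q$ and no other proposed square. A given $Q'$ is affected by at most one currently proposed $Q$, and the squares meeting $Q'$ weigh at most four. Hence
\[ \mathcal V=O\Bigl(s^2+\sum_{Q\text{ proposed}}b_Q^2\Bigr). \]
The last sum has independent terms of size $O(s^2)$ and has mean $O(s^2)$. So $\|\mathcal V\|_{n/2}=O(s^2)$, and Markov's inequality concludes.
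\end{proof}

If adjacent vertices $u,v$ have types $\tau,\tau'$, give the arc $(u,v)$ a weight equal to the mass of the stream from $\tau$ to $\tau'$ on $(u,v)$, divided by $p_\tau(u)p_{\tau'}(v)$. Turn the final masses into weights in the same way, on the edges whose ends both have the type concerned. Call the resulting edge weights $\mu^{\rm link}$, $\mu^Y$ (on $G[Y]$) and $\mu^T$ (on the graphs $G[T_j]$), and let $\mu$ be their sum. They are all $O(1/d)$.

By Lemma~\ref{lem:weak}(2), we ensure the following at every vertex $v$, where $\tau$ is its type.
\begin{equation}\label{eq:ports}
\parbox{0.85\textwidth}{Each stream entering or leaving $v$, and the final mass at $v$, has total weight within $o(1)$ of its total mass at $v$ divided by $p_\tau(v)$.}
\end{equation}
Let $H_0$ be the indicator of the switch edges. By \ref{s:deg}, $\partial(H_0+\mu)=2+o(1)$ at every vertex. We need to know that these small errors do not add up inside a large set with a small boundary.

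\begin{lemma}\label{lem:disc}
We can ensure that $|\ip{\partial(H_0+\mu)-2}{\phi}|\le o(1)\En^+(\phi)$ for all $\phi$.
\end{lemma}
\begin{proof}
In a $4$-cycle, a side $e$ has the same image under $\partial$ as the sum of its two adjacent sides minus the opposite side. Replace each switch edge $e$ by the average of these expressions over the squares with side $e$, weighted by $m_Q$. A polygon has coefficient $O(1/d)$ in this average, and any other square has coefficient $O(1/d^2)$. Thus $\partial H_0=\partial(H_1-H_2-H_3)$, where $H_1$ collects the adjacent sides, $H_2$ the opposite sides of polygons, and $H_3$ the other opposite sides.

By Lemma~\ref{lem:weak}(2), we ensure that $H_3-\mathbb EH_3=o(1/d)$ on every edge: at most $d^2$ edges contribute, each with $a_e=O(1/d^2)$. By Lemmas~\ref{lem:fix} and~\ref{lem:weak}(1), $\mathbb E(H_0+\mu)=2/d+o(1/d)$ on every edge. Put
\[ \xi=\mu+H_1-\mathbb E(\mu+H_1),\qquad\zeta=H_2-\mathbb EH_2. \]
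By \eqref{eq:dual}, it remains to bound $\ip{\partial\xi}\phi$ and $\ip{\partial\zeta}\phi$. We ensure that $\partial\zeta=o(1)$ at every vertex: at most $d^2$ edges contribute, each with $a_e=O(1/d)$. Then also $\partial\xi=o(1)$, by \eqref{eq:ports}.

Let $e$ be an edge of a polygon $f$, and fix a vertex $z(e,f)\notin e$ next to $e$ on $f$. There are signs such that
\begin{equation}\label{eq:route}
\partial1_e=\sum_{g\in f,\ g\ne e}\pm\,\partial1_g-2\cdot1_{f\text{ odd}}\,1_{z(e,f)},
\end{equation}
and the two edges adjacent to $e$ have the sign $+$. To \defin{reroute} weight from $e$ along $f$ is to apply \eqref{eq:route} to it. We will turn each of $\xi$ and $\zeta$ into edge weights of size $o(1/d)$, plus an error vector $t$ with $\|t\|_\infty=o(1)$. The lemma then follows from \eqref{eq:dual} and Lemma~\ref{lem:error}.

Let $D(f)$ consist of the edges $e$ of $f$ with $w(e,f)\ge\theta d$ and their neighbours on $f$. It has $\Ot(1)$ edges, and $z(e,f)\in C_\theta(f)$ for $e\in D(f)$.

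\paragraph{Rerouting $\xi$.}
Each $\xi_e$ is $O(1/d)$, has mean zero, and depends on the statuses of the ends of $e$. For every $f$ and $e\in D(f)$, reroute $\xi_e/d$ along $f$. Consider the new weight of an edge $g=uv$. For all but $O(\theta d)$ polygons through $g$, the set $D(f)$ contains $g$ and both its neighbours. So $g$ keeps $O(\theta/d)$ of its own weight, and the edges adjacent to $g$ contribute
\[ \bigl(\partial\xi(u)+\partial\xi(v)+O(\theta)\bigr)/d=o(1/d). \]
The other edges of the polygons with $w(g,f)>0$ contribute a sum of mean zero. It involves $\Ot(d)$ vertices, each with $c_v=O(d^{-2})$, so we can ensure that it is $\Ot(d^{-3/2})$. A polygon with $w(g,f)=0$ contributes $\Ot(d^{-2})$.

The last terms of \eqref{eq:route} form a vector $t=O(\omega)$ of mean zero. Each term of $t(z)$ depends on two vertices other than $z$. The proof of Observation~\ref{obs:error}, with Lemma~\ref{lem:weak}(2), shows that $t$ is as required.

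\paragraph{Rerouting $\zeta$.}
We have $\zeta_g=\sum_e\zeta_{e,g}$, where $e$ ranges over the edges opposite to $g$ in a quadrilateral polygon, and $\zeta_{e,g}$ is $H_0(e)-4y_e$ times a constant of size $O(1/d)$. By Lemma~\ref{lem:weak}(2), we ensure that $\sum_e|\zeta_{e,g}|=\Ot(1/d)$ for all $g$.

For such a pair, the set of facets $\sigma=e\cup g$ is not a vertex. By Observation~\ref{obs:bundle} and Lemma~\ref{lem:w}, there are at least $d^{1-\alpha}/2$ polygons $f=g-a$ such that $\sigma-a$ is not an edge and $g\in D(f)$. Reroute $\zeta_{e,g}$ from $g$ in equal parts along these polygons. An edge $g'\ne g$ of such a polygon shares only $d-3$ elements with $e$, since $g'\ne\sigma-a$. So for given $e$ and $g'$ there are at most four choices of $g$.

Consequently, the weight that $g'$ receives along the polygons with $w(g',f)>0$ is a centred sum over $\Ot(d^2)$ edges $e$, each with $a_e=\Ot(d^{-2})$. We ensure that it is $\Ot(d^{-3/2})$. The total absolute weight rerouted along any one polygon is $\Ot(d^{-2})$. This handles the polygon with $w(g',f)=0$, and gives $t=\Ot(\omega)$.

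Finally, $t(z)$ is a centred sum with $a_e=\Ot(1/d)$, because $g$ and $z$ determine $f$, and with $\sum_e|a_e|=\Ot(d\,\omega(z))$. So we can ensure that $t(z)=\Ot(d^{-1/2})$. A combination of the entries $t(z)$ as in the definition of an error vector has $a_e=\Ot(1)$ and $\sum_e|a_e|=\Ot(d\sqrt K)$. So it is overwhelmingly $\Ot(K^{1/4})$.
\end{proof}

\subsection{Assembling the pieces}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an outcome satisfying \eqref{eq:ports} and Lemma~\ref{lem:disc}, in which each of $R,T_0,\dots,T_N$ satisfies Lemmas~\ref{lem:lower}, \ref{lem:conn} and~\ref{lem:upper}. The rest of the proof is deterministic.

Apply Theorem~\ref{thm:thin} to each component of the double cover of $G[T_j]$, and call the resulting forest $J_j$. Its maximum degree is at most $9C_0$. Its projection to $G$ is thus a connected graph on $T_j$ of maximum degree at most $\Delta$. Applying thinness to the level sets of $u^\pm\mapsto\pm\phi(u)$ gives, for all $\phi$,
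\begin{equation}\label{eq:thin}
\sum_{u^+v^-\in J_j}\nabla^+\phi(uv)\le\frac{9C_0}\gamma\,\En^+_{T_j}(\phi).
\end{equation}

\paragraph{Covering the vertices by paths.}
We adjust $\mu^{\rm link}$ in four steps.
\begin{enumerate}[nosep]
\item At each rigid exit, scale its arcs to have total weight one.
\item At each entry outside $Y$, scale the arcs from non-rigid exits to make its total one.
\item At each non-rigid exit outside $T_0$, scale the arcs to $Y$ to make its total one.
\item At each entry of $Y$, scale the arcs from $T_0$ to make its total one.
\end{enumerate}
No step disturbs an earlier one. By \ref{s:share} and \eqref{eq:ports}, all factors are $1+o(1)$. The new weights $\mu'$ differ from $\mu^{\rm link}$ by $o(1/d)$. They give weight one to every entry and exit, except that the exit of $u\in T_0$ has weight $s(u)=1/2+o(1)$.

Root the trees of $J_0$. With each node, associate the set of vertices $u\in T_0$ such that $u^+$ is that node or one of its descendants. These sets form a laminar family. At a root, the sum of $s$ over the set is an integer. Indeed, it is the number of entries minus the number of exits outside $T_0$; if $G$ is bipartite, count the exits on one side and the entries on the other.

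By \ref{t:lam}, we can round $\mu'$ to a set of arcs in its support, called \defin{links}, with these properties. Every entry, and every exit outside $T_0$, is used exactly once. The exit of $u\in T_0$ is used $\hat s(u)\in\{0,1\}$ times. The sum of $\hat s-s$ over each set of the family is at most one in absolute value, and is zero at the roots. Summation by parts along $J_0$ yields
\begin{equation}\label{eq:round}
|\ip{\hat s-s}\phi|\le\sum_{u^+v^-\in J_0}\nabla^+\phi(uv).
\end{equation}

Let $H$ consist of the links and the switch edges. No edge occurs twice, by \ref{s:acyclic} and because a link between two switches changes the level. The vertices of $Y,T_1,\dots,T_N$, and those of $T_0$ with an unused exit, have degree one in $H$. We call them \defin{ends}; no edge of $H$ joins two ends. All other vertices have degree two.

Let $H^*$ be $H$ together with all four sides of every switch. By \ref{s:acyclic}, following links backwards from any vertex leads to a switch of level $1$. From there, the links at the vertices numbered $2$ lead to switches of levels $2,\dots,N$. The switch of level $j$ has a link to $T_j$. Therefore \emph{every component of $H^*$ meets each of $T_1,\dots,T_N$}.

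\paragraph{Connecting the components.}
Choose a spanning tree of the projection of each of $J_1,\dots,J_N$. Their union is a forest of maximum degree at most $\Delta$; colour its vertices properly in black and white. After contracting the components of $H^*$, this forest contains $N=\Delta^2$ disjoint spanning trees.

Give weight $1/\Delta$ to the edges of these trees. This vector lies in the base polytope of the union of $\Delta$ copies of the graphic matroid, and it has weight at most one at each black vertex. By \ref{t:mat}, there are $\Delta$ disjoint spanning trees that together use each black vertex at most once. Give weight $1/\Delta$ to their edges, and apply \ref{t:mat} to the graphic matroid and the white vertices. We obtain a matching $M$, contained in the projections of $J_1,\dots,J_N$, such that $H^*\cup M$ is connected.

\paragraph{Matching the remaining ends.}
Let $X$ be the set of vertices of degree one in $H\cup M$. It has even size, and $R\subseteq Y\subseteq X$. We show that $G[X]$ has a perfect matching, starting from the weights $\mu^Y$. Their defect is
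\[ \Theta:=1_X-\partial\mu^Y=\bigl(2-\partial(H_0+\mu)\bigr)+\partial(\mu^{\rm link}-\mu')-(\hat s-s)-\partial1_M+\partial\mu^T. \]

Let $\phi$ be the $+$-extension of a function on $R$. The first two terms contribute $o(1)\En^+(\phi)$ to $\ip\Theta\phi$, by Lemma~\ref{lem:disc} and \eqref{eq:dual}. The last three contribute $O(1/\gamma)\sum_j\En^+_{T_j}(\phi)$, by \eqref{eq:thin}, \eqref{eq:round} and $\mu^T\le1/(\gamma d)$. Each $T_j$ is disjoint from $R$, so Lemma~\ref{lem:upper} applies to it with $B=2/\eta$. Together with Lemma~\ref{lem:lower} for $R$, this gives
\begin{equation}\label{eq:final}
|\ip\Theta\phi|\le O(N\gamma/\eta)\,C(\eta)\,\En^+_R(\phi)\le\frac\eta2\,\En^+_R(\phi).
\end{equation}
The implied constant is absolute, so the last inequality holds by the choice of $\gamma$.

For every $u\in X\setminus R$, distribute $\Theta(u)$ evenly over the edges from $u$ to $R$, and add this to $\mu^Y$. The new defect $\Theta'$ is supported on $R$, and $\ip{\Theta'}\phi=\ip\Theta\phi$ by the definition of the $+$-extension. By \eqref{eq:final} and linear programming duality, $\Theta'$ is the image under $\partial$ of weights on $G[R]$ of absolute value at most $\eta/(2d)$. Add these too, and call the result $\mu^*$. Then $\partial\mu^*=1$ on $X$.

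We have $\mu^Y\ge\eta/d$ on $G[Y]$. Moreover $\Theta=o(1)$ on $Y$, and $\Theta=1$ on $X\setminus Y$. So $0\le\mu^*=O(1/d)$, and $\mu^*\ge\eta/(2d)$ on every edge of $G[X]$ that meets $R$.

We check that every cut $(S,X\setminus S)$ has weight at least one.
\begin{itemize}[nosep]
\item If a side has $n\le2K$ vertices, the weight is at least $n-O(n(n-1)/d)\ge1$.
\item If both sides have more than $2K$ vertices of $R$, the weight is $\Omega(K)$ by Lemma~\ref{lem:conn}.
\item Otherwise, say $|S\cap R|\le2K<|S|$. Each vertex of $S$ sends weight $\Omega(1)$ to $R\setminus S$, so the weight is again $\Omega(K)$.
\end{itemize}
By \ref{t:pm}, $G[X]$ has a perfect matching $M'$.

\paragraph{Merging the cycles.}
The graph $H\cup M\cup M'$ is a $2$-factor of $G$. It contains two opposite sides of every switch, and its union with the switches is connected. If it has more than one cycle, then these two sides lie on different cycles for some switch. Exchange them for the other two sides of that switch. This merges the two cycles, and it preserves both properties because the switches are vertex-disjoint. Repeating the exchange gives a Hamiltonian cycle.
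\end{proof}

\begin{thebibliography}{AGM+17}\small
\bibitem[AGM+17]{AGMOS} A. Asadpour, M. Goemans, A. M\k{a}dry, S. Oveis Gharan and A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. \emph{Oper. Res.} 65, 2017.
\bibitem[BP22]{BP} B. Benedetti and M. Pavelka. Higher-dimensional counterexamples to Hamiltonicity. arXiv:2207.06891.
\bibitem[BHLR26]{BHLR} M. Bonamy, M. Hoffmann, C. Legrand-Duchesne and G. Rote. A Gray code for arborescences of tournaments. arXiv:2603.28614.
\bibitem[BBLM05]{BBLM} S. Boucheron, O. Bousquet, G. Lugosi and P. Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33, 2005.
\bibitem[BJ26]{BJ} D. Brada\v c and O. Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043.
\bibitem[Che26]{Che} X. Chen. Knuth's arborescence problem: listing trees one arc change at a time. arXiv:2612.28753.
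\bibitem[CHS26]{CHS} M. Christoph, Z. Hunter and B. Sudakov. Thinning and sprinkling: from robust sampling to almost Hamiltonicity. arXiv:2609.30165.
\bibitem[CSW89]{CSW} J. Conway, N. Sloane and A. Wilks. Gray codes for reflection groups. \emph{Graphs Combin.} 5, 1989.
\bibitem[Fis77]{Fis} S. Fisk. Geometric coloring theory. \emph{Adv. Math.} 24, 1977.
\bibitem[Gr\"u70]{Gru} B. Gr\"unbaum. Polytopes, graphs, and complexes. \emph{Bull. Amer. Math. Soc.} 76, 1970.
\bibitem[Izm15]{Izm} I. Izmestiev. Color or cover. arXiv:1503.00605.
\bibitem[Kho86]{Kho} A. Khovanskii. Hyperplane sections of polyhedra, toroidal manifolds, and discrete groups in Lobachevskii space. \emph{Funct. Anal. Appl.} 20, 1986.
\bibitem[Kle66]{Kle} V. Klee. Paths on polyhedra II. \emph{Pacific J. Math.} 17, 1966.
\bibitem[Knu11]{Knu} D. Knuth. \emph{The Art of Computer Programming}, volume 4A. Addison-Wesley, 2011.
\bibitem[KSSW25]{KSSW} V. K\"orber, T. Schnieders, J. Stricker and J. Walizadeh. Hamiltonian cycles in simplicial and supersolvable hyperplane arrangements. arXiv:2508.14538.
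\bibitem[Lov76]{Lov} L. Lov\'asz. On some connectivity properties of Eulerian graphs. \emph{Acta Math. Acad. Sci. Hungar.} 28, 1976.
\bibitem[MP15]{MP} T. Manneville and V. Pilaud. Graph properties of graph associahedra. \emph{S\'em. Lothar. Combin.} 73, 2015.
\bibitem[M\"ut23]{Mut} T. M\"utze. Combinatorial Gray codes---an updated survey. \emph{Electron. J. Combin.}, DS26, 2023.
\bibitem[M\"uy26]{Muy} A. M\"uyesser. Hamiltonicity of mildly pseudorandom regular graphs. arXiv:2609.35766.
\bibitem[Ope26a]{OAIa} OpenAI. The strong thin tree conjecture. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem[Ope26b]{OAIb} OpenAI. Paired states and Hamiltonian cycles in cubic bipartite planar graphs. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem[RR72]{RR} V. Rao and N. Raju. On tree graphs of directed graphs. \emph{IEEE Trans. Circuit Theory} 19, 1972.
\bibitem[RB73]{RB} M. Rosenfeld and D. Barnette. Hamiltonian circuits in certain prisms. \emph{Discrete Math.} 5, 1973.
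\bibitem[Sch03]{Sch} A. Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem[Tut46]{Tut} W. Tutte. On Hamiltonian circuits. \emph{J. London Math. Soc.} 21, 1946.
\end{thebibliography}

\end{document}
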